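\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newcommand{\BZ}{\mathbb Z}\newcommand{\BN}{\mathbb N}\newcommand{\BC}{\mathbb C}
\newcommand{\CC}{\mathcal C}\newcommand{\CM}{\mathcal M}\newcommand{\CN}{\mathcal N}
\newcommand{\CT}{\mathcal T}\newcommand{\CU}{\mathcal U}
\newcommand{\Sk}{\mathrm{Sk}}\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\bi}{\mathbf i}\newcommand{\bj}{\mathbf j}
\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Monoidal categorification of cluster and skein algebras of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Fock--Goncharov cluster algebra of type $SL_n$ attached to any unpunctured marked surface has a monoidal categorification. There is no restriction on $n$ or on the genus.

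In the special case $n=2$, we deduce that the Kauffman bracket skein algebra of any compact oriented surface with nonempty boundary is the Grothendieck ring of an abelian monoidal category. This answers a question of D.~Thurston for all such surfaces.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Monoidal categorification}
Following Hernandez and Leclerc \cite{HL}, a monoidal categorification of a cluster algebra is an abelian monoidal category whose Grothendieck ring is that algebra, and in which the cluster monomials are classes of real simple objects. The simple objects then form a basis with nonnegative structure constants. Such categories have been constructed for
\begin{enumerate}
\item acyclic quivers (see \cite{Na} and \cite{KQ});
\item unipotent subgroups of symmetric Kac--Moody groups (see \cite{KKKO2});
\item cluster algebras coming from quantum affine algebras and from affine Grassmannians (see \cite{KKOP} and \cite{CW});
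\item double Bott--Samelson cells of symmetric type, up to the treatment of frozen variables (see \cite{Q2}, and see \cite{Bi} for twisted products of flag varieties).
\end{enumerate}

\subsection{Main result}
By a \emph{marked surface} we mean a connected compact oriented surface $\Sigma$ with nonempty boundary, together with finitely many marked points on the boundary, at least one on each component. Disks with fewer than three marked points are excluded.

For $n\ge2$ and a triangulation $\Delta$ of $\Sigma$, Fock and Goncharov \cite{FG1} defined a quiver $Q_n(\Delta)$. It describes the cluster structure on the moduli space of decorated $SL_n$-local systems on $\Sigma$ (see also \cite{GS2} and \cite{IOS}). The list above covers disks, and annuli when $n=2$. We treat all marked surfaces.

\begin{theorem}[Theorem~\ref{thm:FG}]\label{A}
Let $s$ be a quantum seed whose mutable quiver is that of $Q_n(\Delta)$, with arbitrary frozen variables. Then the quantum upper cluster algebra $\CU(s)$ has a monoidal categorification.

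In particular, $\CU(s)$ has a basis that contains all cluster monomials and whose structure constants lie in $\BN[v^{\pm1}]$.
\end{theorem}

The category is built from finite-dimensional modules over a quiver Hecke algebra, whose Dynkin diagram is modelled on a spine of $\Sigma$.

\subsection{Special case: skein algebras}
D.~Thurston \cite{Th} studied positive bases of skein algebras and asked for a monoidal categorification. The bands are the natural candidates for the simple objects.

Positivity of the bracelets was proved by Thurston in the classical limit and by Mandel and Qin \cite{MQ} in the quantum case. Queffelec and Wedrich \cite{QW} categorified skein modules using Khovanov homology, and Queffelec \cite{Qu} used foams to prove positivity of the Jones--Wenzl basis. The closest result known to us is due to Allegretti, Kim and Shan \cite{AKS}. They categorify skein algebras of surfaces of genus zero by derived categories of coherent sheaves arising from Coulomb branches. We remove the restriction on the genus and obtain abelian categories.

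\begin{theorem}[Theorems~\ref{thm:Muller} and \ref{thm:Kauffman}]\label{B}
(1) The localized skein algebra of a marked surface with at least two marked points has a monoidal categorification.

(2) The Kauffman bracket skein algebra of a connected compact oriented surface with nonempty boundary is the Grothendieck ring of an abelian monoidal category.
\end{theorem}

Qin and Shen \cite{QS} showed that the bands form the common triangular basis. Combining their theorem with ours, we find that the simple objects are exactly the bands (Corollary~\ref{cor:band}).

Our method does not cover closed surfaces, cluster algebras of surfaces with interior marked points, or groups outside type $A$.

\subsection{Our strategy}
The key ingredient is the thickening of Bao and He \cite{BH}. They add vertices $\infty$ to a Dynkin diagram and insert the new simple reflections between the factors of a twisted product of flag varieties. The twisted product is then governed by a single flag variety of a larger Kac--Moody group. The idea has since been applied to cluster structures \cite{BY} and to canonical bases \cite{FH}.

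A fan of triangles is a twisted product, and its quiver is the quiver of a word in type $A_{n-1}$. A single word only produces disks. We take one copy of $A_{n-1}$ for each of several fans. Whenever two fans are glued along an edge, we add a vertex $\infty$ joining the two copies, and we use the new letter $n$ times. This realizes the whole surface by one word (Proposition~\ref{prop:word}). A second thickening, as in \cite{BH}, makes the word reduced.

The categorification of Kang, Kashiwara, Kim and Oh \cite{KKKO2} then applies, and it remains to freeze some variables and change the coefficients. For bases, these two operations are due to Qin \cite{Q1,Q2}. We carry them out for categories, using the localization of Kang, Kashiwara and Kim \cite{KKK}.

\section{Cluster algebras and quiver Hecke algebras}

\subsection{Quantum seeds}\label{ss:seed}
We follow \cite{BZ}. A \emph{quantum seed} $s$ consists of
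\begin{itemize}
\item a finite set $J$, and a subset $K\subset J$ of mutable indices;
\item an integer $J\times K$ matrix $B$ whose $K\times K$ part is skew-symmetric;
\item a skew-symmetric integral form $\Lambda$ on $\BZ^J$ such that
\end{itemize}
\begin{equation}\label{eq:comp}
\Lambda(a,Be_k)=d\,a_k\qquad(a\in\BZ^J,\ k\in K).
\end{equation}
Here $d$ is a nonzero even integer. Evenness can always be arranged by adjoining a square root of $v$ below. By \eqref{eq:comp}, $B$ is injective. The $K\times K$ part of $B$ defines the \emph{mutable quiver} of $s$.

The quantum torus $\CT(s)$ has the $\BZ[v^{\pm1}]$-basis $\{X^a\}_{a\in\BZ^J}$, with $X^aX^{a'}=v^{\Lambda(a,a')}X^{a+a'}$. We write $X_j=X^{e_j}$. Mutation at $k\in K$ replaces $X_k$ by
\[X'_k=X^{-e_k+[Be_k]_+}+X^{-e_k+[-Be_k]_+}.\]
The upper cluster algebra $\CU(s)$ is the intersection of the tori of all seeds obtained from $s$ by mutations. Thus frozen variables are invertible in $\CU(s)$. By \cite[\S5]{BZ},

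(a) {\it $\CU(s)=\bigcap_{k\in K}\CT_k(s)$, where $\CT_k(s)\subset \CT(s)$ is spanned by the elements $X^aX_k^m$ and $X^a(X'_k)^m$ with $a_k=0$ and $m\ge0$.}

In particular, $\CT(s)$ and $\CU(s)$ are graded by $\Gamma(s)=\BZ^J/B\BZ^K$. An element is \emph{pointed at $g\in\BZ^J$} if it has the form $X^g+\sum_{0\ne m\in\BN^K}c_mX^{g+Bm}$.

A \emph{monoidal categorification} of $\CU(s)$ is a $\BC$-linear abelian monoidal category $\CM$ of finite length, with exact tensor product and a grading shift $v$, together with an isomorphism $K(\CM)\cong\CU(s)$ of $\BZ[v^{\pm1}]$-algebras. We require every cluster monomial to be the class of a simple object $S$ that is \emph{real}, meaning that $S\otimes S$ is simple.

\subsection{The quiver of a word}\label{ss:word}
We allow arrows of half-integral weight between frozen vertices. Weights add, and opposite arrows cancel. To \emph{amalgamate} quivers is to identify some of their frozen vertices, which may then become mutable. Amalgamation commutes with mutation at the other vertices \cite{FG2}.

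Let $(a_{ij})_{i,j\in I}$ be a symmetric generalized Cartan matrix, and let $\bi$ be a word in $I$. Draw a horizontal line, called a \emph{level}, for each $i\in I$, and mark the letters of $\bi$ on their levels from left to right. The marks cut the levels into \emph{chambers}.

The chambers are the vertices of a quiver $Q(\bi)$. A letter $i$, with the chamber $l$ on its left and the chamber $r$ on its right, contributes
\begin{itemize}
\item an arrow $r\to l$ of weight $1$;
\item arrows $l\to c\to r$ of weight $|a_{ij}|/2$ for each $j\ne i$, where $c$ is the chamber of level $j$ directly above or below the letter.
\end{itemize}
The bounded chambers are the mutable vertices. They span the full subquiver $Q^\circ(\bi)$. A commutation move does not change $Q(\bi)$. If $a_{ij}=-1$, a braid move $iji\to jij$ is the mutation at the chamber between the two letters $i$ (see \cite{FG2}).

Let $B_\bi$ be the exchange matrix of $Q(\bi)$, with the rows of the leftmost chambers omitted.

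(a) {\it The rows of $B_\bi$, and of any mutation of $B_\bi$, span the full lattice of integer row vectors.}

Indeed, for a bounded chamber $k$, let $k^+$ be the next chamber on its level. There is one arrow $k^+\to k$, and $k^+$ is not joined to any chamber that ends before $k$ does. So the rows $k^+$ form a triangular matrix with $\pm1$ on the diagonal. Mutation multiplies $B_\bi$ on both sides by invertible integer matrices.

\subsection{Quiver Hecke algebras}\label{ss:KLR}
Suppose that $\bi$ is a reduced word for an element $w$ of the Weyl group. Then $B_\bi$ is the exchange matrix of a quantum seed $t_\bi$. Let $\CC$ be the category $\CC_w$ of \cite{KKKO2}. It consists of finite-dimensional graded modules over the symmetric quiver Hecke algebra over $\BC$. It is closed under subquotients and under the convolution product $\circ$, which is exact.

Given $d$, we allow gradings in $\frac1d\BZ$ and let $v$ be the shift by $\pm\frac1d$. We choose the sign so that $t_\bi$ satisfies \eqref{eq:comp} with this $d$. We use the following results, in which $t$ is any seed obtained from $t_\bi$ by mutations.

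(a) {\it $K(\CC)$ is a subalgebra of $\CU(t)$, and inverting the frozen variables in $K(\CC)$ gives $\CU(t)$. For $a\in\BN^J$, the element $X^a$ of $\CT(t)$ is the class of a real simple module.} See \cite[\S11]{KKKO2} and \cite{GY}.

(b) {\it Each simple module has a unique grading shift, independent of $t$, whose class is pointed. Nonisomorphic modules normalized in this way are pointed at different vectors.} See \cite{KK}.

For a module $M$, let $M_z=\BC[z]\otimes M$ be its affinization.

(c) {\it There are homogeneous $\BC[z]$-linear maps $R_{M,N}:M_z\circ N\to N\circ M_z$, natural in $N$, such that $R_{M,N\circ N'}=(1\circ R_{M,N'})(R_{M,N}\circ1)$. Their degree depends only on the weights of $M$ and $N$. If $M$ is real simple and $N$ is simple, then $M\circ N$ is simple if and only if $R_{M,N}$ is a power of $z$ times an isomorphism.} See \cite[\S1]{KKK} and \cite[\S3]{KKKO1}.

\subsection{Fock--Goncharov quivers}\label{ss:FG}
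Subdivide an oriented triangle into $n^2$ small triangles in the standard way, and discard its three corners. Direct each small edge in the same way as the side parallel to it, with the sides running clockwise. Give weight $\frac12$ to the small edges on the sides, and weight $1$ to the others.

The quiver $Q_n(\Delta)$ is the amalgamation of these quivers over the triangles of $\Delta$. Its mutable part $Q_n^\circ(\Delta)$ is spanned by the vertices not on $\partial\Sigma$. Any two triangulations are related by flips, and a flip is a composition of mutations \cite[\S10]{FG1}. Hence

(a) {\it the mutation class of $Q^\circ_n(\Delta)$ depends only on $n$ and $\Sigma$.}

\section{The thickening of a surface}

\subsection{Triangles}
We first recall the quivers that Goncharov and Shen \cite{GS1,GS2} attach to a triangle, and we verify the property that we need.

Let $\bj$ be a reduced word for the longest element of $S_n$. Label the wires of its wiring diagram by their initial positions. We obtain a quiver $\Theta(\bj)$ from $Q(\bj)$ by adding frozen vertices $b_1,\dots,b_{n-1}$ and the following arrows.
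\begin{itemize}
\item Let $l$ and $r$ be the chambers on the left and right of the crossing of the wires $k$ and $k+1$. We add $l\to b_k\to r$ with weight $1$.
\item We join $b_k$ and $b_{k+1}$ by an arrow of weight $\frac12$, directed from the later of their two crossings to the earlier one.
\end{itemize}

\begin{lem}\label{lem:triangle}
The quivers $\Theta(\bj)$ are all related by mutations at bounded chambers.
\end{lem}

\begin{proof}
The crossings attached to $b_k$ and $b_{k+1}$ share a wire. So a commutation move does not reorder them, and it does not change $\Theta(\bj)$.

Consider a braid move $iji\to jij$. Let $l,m,r$ be the three chambers involved on level $i$, and let $c,c'$ be the two on level $j$. The arrows of $Q(\bj)$ at $m$ are $r\to m\to l$ and $c\to m\to c'$. The move exchanges the first and third crossings. The middle crossing involves the smallest and the largest of three wires, so it carries no vertex $b_k$. We mutate at $m$. By \S\ref{ss:word}, only the arrows at the vertices $b_k$ need to be checked.

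If the first crossing carries $b$, then $l\to b\to m$ becomes $m\to b\to c'$. These are the arrows prescribed for the third crossing of $jij$. If the third crossing carries $b'$, then $m\to b'\to r$ becomes $c\to b'\to m$, as prescribed for the first crossing of $jij$. If both $b$ and $b'$ are present, the mutation also adds an arrow $b\to b'$. This reverses the arrow $b'\to b$ of weight $\frac12$, as required.
\end{proof}

We use two particular words:
\[
\bj_+=\pi_1\pi_2\cdots\pi_{n-1},\qquad \bj_-=\pi'_1\pi'_2\cdots\pi'_{n-1},
\]
where $\pi_k=(k,k-1,\dots,1)$ and $\pi'_k=(n-k,n-k+1,\dots,n-1)$. The following facts are read off from the wiring diagrams.

(a) {\it In $\bj_+$, the vertex $b_k$ is attached to the last letter of $\pi_k$. In $\bj_-$, the vertex $b_{n-k}$ is attached to the last letter of $\pi'_k$.}

(b) {\it $\Theta(\bj_+)$ is the quiver of the subdivided triangle in \S\ref{ss:FG}. The vertices $b_1,\dots,b_{n-1}$ lie on the base, from left to right, and the chambers of level $i$ form the row at height $i$.}

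We call the corner opposite to the base the \emph{apex}. A \emph{fan} is a sequence of triangles with a common apex, in which the right side of each triangle is glued to the left side of the next. Apart from the vertices $b_k$, amalgamation along a fan is concatenation of words.

\subsection{The thickened diagram}\label{ss:thick}
Let $\Sigma$ be a marked surface. As an unmarked surface, it is a disk with some untwisted bands attached. We model this as follows.

Take a fan $T_1,\dots,T_m$, which we call the \emph{central fan}. For each band, choose two triangles $T_p,T_{p'}$ with $p<p'$, in the order in which the feet of the bands occur. Call these triangles \emph{paired}. For each band, take a new fan $(T'_p,T'_{p'})$ of two triangles. Glue the base of $T'_p$ to that of $T_p$, and the base of $T'_{p'}$ to that of $T_{p'}$, compatibly with the orientations.

We leave at least $M\ge1$ unpaired triangles before, between and after the paired ones, where $M$ is the number of marked points of $\Sigma$. Each new fan is a band, one side of which has been shrunk to a boundary point. So we obtain a marked surface $\Sigma^+$ with a triangulation $\Delta^+$, homeomorphic to $\Sigma$ as an unmarked surface. Every boundary component of $\Sigma^+$ passes along one of the gaps between the feet, so it has at least $M$ marked points.

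Now take one copy of the Dynkin diagram $A_{n-1}$ for each fan. For each paired triangle $T_p$, add a vertex $\infty_p$. Join it by simple edges to the vertex $1$ of the central copy and to the vertex $n-1$ of the copy belonging to $T'_p$.

We define a word $\bi=\bi_1\bi_2\cdots\bi_m$ in this diagram. If $T_p$ is unpaired, then $\bi_p=\bj_+$ in the central copy. If $T_p$ is paired, then
\begin{equation}\label{eq:block}
\bi_p=\infty_p\ \pi_1\pi'_1\ \infty_p\ \pi_2\pi'_2\ \infty_p\ \cdots\ \infty_p\ \pi_{n-1}\pi'_{n-1}\ \infty_p,
\end{equation}
where the $\pi_k$ are written in the central copy and the $\pi'_k$ in the copy of $T'_p$.

\begin{example}
Let $n=2$, let $\Sigma$ be a torus with one hole, and let $M=1$. The three fans give vertices $a,b,c$. Number the paired triangles $1,\dots,4$. Then $\infty_1,\infty_3$ are joined to $a$ and $b$, while $\infty_2,\infty_4$ are joined to $a$ and $c$. The word is
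\[
a\,(\infty_1ab\,\infty_1)\,a\,(\infty_2ac\,\infty_2)\,a\,(\infty_3ab\,\infty_3)\,a\,(\infty_4ac\,\infty_4)\,a.
\]
\end{example}

\begin{prop}\label{prop:word}
The quiver $Q_n^\circ(\Delta^+)$ is mutation equivalent to $Q^\circ(\bi)$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:triangle}, we may replace $\Theta(\bj_+)$ by $\Theta(\bj_-)$ in every triangle $T'_p$. Let $Q$ be the resulting quiver. We show that its mutable part is $Q^\circ(\bi)$.

The letters of $\bi$ in the central copy spell $\bj_+^m$. The letters in any other copy spell $\bj_-\bj_-$, with $T'_p$ preceding $T'_{p'}$ because $p<p'$. Different copies are not joined in the diagram. So the bounded chambers on these levels are the mutable vertices of $Q$ that do not lie on a base, and the arrows among them agree.

The other mutable vertices lie on the glued bases. Fix a paired triangle $T_p$. The gluing identifies its vertex $b_k$ with the vertex $b_{n-k}$ of $T'_p$. Call this vertex $\beta_k$. It is attached to the last letter of $\pi_k$ and to the last letter of $\pi'_k$. Thus the arrows of $Q$ at $\beta_k$ are $l\to\beta_k\to r$ for each of these two letters, together with the arrows along the base. In both triangles the crossing of $\beta_{k+1}$ is later than that of $\beta_k$. So the two arrows of weight $\frac12$ add up to one arrow $\beta_{k+1}\to\beta_k$.

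We match $\beta_k$ with the $k$-th bounded chamber of level $\infty_p$. The letters $\infty_p$ give the arrows $\beta_{k+1}\to\beta_k$. By \eqref{eq:block}, exactly one letter of each level adjacent to $\infty_p$ lies over $\beta_k$, namely the last letter of $\pi_k$ or of $\pi'_k$. Such a letter contributes $l\to\beta_k\to r$ with weight $\frac12$. The two letters $\infty_p$ bounding $\beta_k$ contribute the same arrows, again with weight $\frac12$. There are no other arrows at $\beta_k$ in $Q^\circ(\bi)$. The proposition is proved.
\end{proof}

\subsection{Reduced words}
The word $\bi$ need not be reduced. We repair this by the thickening map of \cite{BH}. For $\bi=(i_1,\dots,i_r)$, add vertices $*_1,\dots,*_{r-1}$, with Cartan entries $-2$ between each of them and every other vertex. Set
\[th(\bi)=(i_1,*_1,i_2,*_2,\dots,*_{r-1},i_r).\]
Any two neighbouring letters generate an infinite dihedral group. So no braid move applies to $th(\bi)$, and it is reduced by the theorem of Tits. Each new letter occurs only once, so $Q^\circ(th(\bi))=Q^\circ(\bi)$.

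\begin{thm}\label{thm:embed}
Let $\Delta$ be a triangulation of a marked surface and let $n\ge2$. There is a reduced word $\tilde\bi$ in a symmetric Kac--Moody Weyl group such that $Q_n^\circ(\Delta)$ is a full subquiver of a quiver mutation equivalent to $Q^\circ(\tilde\bi)$.
\end{thm}

\begin{proof}
Gluing a triangle to a boundary arc adds one marked point to that boundary component. So $\Delta$ extends to a triangulation $\Delta'$ of $\Sigma^+$, and $Q_n^\circ(\Delta)$ is a full subquiver of $Q_n^\circ(\Delta')$. By \S\ref{ss:FG}(a) and Proposition~\ref{prop:word}, we may take $\tilde\bi=th(\bi)$.
\end{proof}

\section{Categorification theorem}

The goal of this section is the following result.

\begin{thm}\label{thm:cat}
Let $\bi$ be a reduced word in a symmetric Kac--Moody Weyl group. Let $s$ be a quantum seed whose mutable quiver is a full subquiver of a quiver mutation equivalent to $Q^\circ(\bi)$. Then $\CU(s)$ has a monoidal categorification.

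Moreover, the simple objects can be normalized by grading shifts so that, in each seed mutation equivalent to $s$, their classes are pointed at pairwise different vectors.
\end{thm}

We fix notation. Let $K$ be the set of mutable indices of $s$ and $F_s$ the set of its frozen indices. Write $B_s$ and $\Lambda_s$ for its matrix and its form. Let $\CC$ be as in \S\ref{ss:KLR}, for the integer $d$ of $s$.

Choose a seed $t$ of $\CC$, with index set $J\supset K$, whose quiver restricts on $K$ to that of $s$. Put $F=J\setminus K$. Let $t'$ be the seed obtained from $t$ by declaring all of $F$ frozen. Write $B$ and $\Lambda$ for the matrix and the form of $t'$, and put $\Gamma=\Gamma(t')$. Let $M_j$ be the simple module with class $X_j$.

\subsection{Freezing}\label{ss:freeze}
We call a module $N\in\CC$ \emph{regular} if $R_{M_j,N}$ is a power of $z$ times an isomorphism for every $j\in F$. By \S\ref{ss:KLR}(c), a simple module $S$ is regular if and only if $M_j\circ S$ is simple for all $j\in F$.

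For $\gamma\in\Gamma$, let $\CC_\gamma$ be the full subcategory of regular modules all of whose composition factors have classes in $\CT(t')_\gamma$.

\begin{lem}\label{lem:regular}
(1) Every regular simple module lies in some $\CC_\gamma$. Once normalized, its class is pointed with respect to $t'$.

(2) Each $\CC_\gamma$ is closed under subquotients and direct sums, and $\CC_\gamma\circ\CC_{\gamma'}\subset\CC_{\gamma+\gamma'}$.

(3) For $j\in F$, there are homogeneous isomorphisms $r_j(N):M_j\circ N\to N\circ M_j$, natural in $N\in\CC_\gamma$, such that $r_j(N\circ N')=(1\circ r_j(N'))(r_j(N)\circ1)$.
\end{lem}

\begin{proof}
(1) Let $S$ be regular, simple and normalized. Write $[S]=\sum_m c_mX^{g+B_tm}$ with $c_0=1$, where $B_t$ is the matrix of $t$. For $j\in F$, the elements $X_j$ and $[S]$ commute up to a power of $v$. If $j$ is mutable in $t$, then \eqref{eq:comp} forces $m_j=0$ whenever $c_m\ne0$. So only vectors $m\in\BN^K$ occur.

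(2) Suppose that $R_{M_j,N}=z^eR'$ with $R'$ invertible, and let $N_1\subset N$ be a submodule. The module $(N/N_1)\circ(M_j)_z$ has no $z$-torsion. Hence $R'$ maps $(M_j)_z\circ N_1$ into $N_1\circ(M_j)_z$. So $R'$ is block triangular with square diagonal blocks, and these are invertible. Thus subquotients of $N$ are regular, with the same exponent $e$.

We claim that this exponent depends only on $j$ and $\gamma$, for $0\ne N\in\CC_\gamma$. We may assume that $N$ is simple. The exchange relations are homogeneous for the weight grading, so $\gamma$ determines the weight of $N$. Hence it determines the degree of $R_{M_j,N}$. The degree of $R'$ is determined by the power of $v$ relating $X_j[N]$ to $[N]X_j$. This depends only on $\gamma$, since $\Lambda(e_j,Be_k)=0$ for $k\in K$. The claim follows, and so $\CC_\gamma$ is closed under direct sums.

If $N\in\CC_\gamma$ and $N'\in\CC_{\gamma'}$, then $N\circ N'$ is regular by \S\ref{ss:KLR}(c). So its composition factors are regular, and their classes are homogeneous by (1). These classes are linearly independent, and $[N][N']$ has degree $\gamma+\gamma'$. Hence each of them has degree $\gamma+\gamma'$.

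(3) Take $r_j(N)=R'|_{z=0}$. It is natural because $e$ is constant on $\CC_\gamma$.
\end{proof}

\begin{prop}\label{prop:freeze}
We have $\CU(t')=\bigcup_{\nu\in\BN^F}X^{-\nu}\bigl(\bigoplus_\gamma K(\CC_\gamma)\bigr)$.
\end{prop}

\begin{proof}
Denote the right-hand side by $\CU'$. It is a $\BZ[v^{\pm1}]$-submodule of $\CU(t')$, and it is stable under multiplication by $X_j^{\pm1}$ for $j\in F$.

We first show that $K(\CC)\subset\CU'$. For a module $N$, let $|N|$ be the sum of the coefficients of $[N]\in\CT(t)$ at $v=1$. If $a\in\BN^J$ is large, then $X^a[N]$ is a linear combination of the $X^{a'}$ with $a'\in\BN^J$. By \S\ref{ss:KLR}(a), its coefficients are composition multiplicities. So $|N|$ is a positive integer for $N\ne0$.

Let $S$ be simple. We use induction on $|S|$. If $S$ is regular, then $[S]\in\CU'$ by Lemma~\ref{lem:regular}. Otherwise $M_j\circ S$ is not simple for some $j\in F$. Since $|M_j\circ S|=|S|$, each of its composition factors $S'$ has $|S'|<|S|$. Hence $X_j[S]\in\CU'$, and so $[S]\in\CU'$.

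Now let $f\in\CU(t')$. For large $\nu\in\BN^F$, no negative power of any $X_j$ with $j\in F$ occurs in $X^\nu f$. By \S\ref{ss:seed}(a), $X^\nu f$ lies in $\CT_k(t)$ for every mutable index $k$ of $t$, so it lies in $\CU(t)$. After increasing $\nu$, it lies in $K(\CC)$ by \S\ref{ss:KLR}(a). Thus $f\in\CU'$.
\end{proof}

\subsection{Change of coefficients}
By \S\ref{ss:word}(a), every frozen row of $B_s$ is an integer combination of the rows of $B$. So there is a linear map $\phi:\BZ^J\to\BZ^{K\sqcup F_s}$ such that
\[\phi(a)|_K=a|_K,\qquad \phi B=B_s.\]
Put $L=\Gamma\oplus\BZ^{F_s}$. By \eqref{eq:comp}, the formula
\[\omega\bigl((a,\alpha),(a',\alpha')\bigr)=\Lambda_s(\phi a+\alpha,\phi a'+\alpha')-\Lambda(a,a')\]
defines a bilinear form on $L$.

For $\lambda=(\gamma,\alpha)\in L$, let $\bar\lambda\in\Gamma(s)$ be the class of $\phi\gamma+\alpha$. Define
\[\Psi_\lambda:\CT(t')_\gamma\longrightarrow\CT(s)_{\bar\lambda},\qquad X^a\longmapsto X^{\phi a+\alpha}.\]
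This map is bijective, because $B$ and $B_s$ are injective. By the definition of $\omega$,
\begin{equation}\label{eq:Psi}
\Psi_\lambda(f)\,\Psi_{\lambda'}(f')=v^{\omega(\lambda,\lambda')}\,\Psi_{\lambda+\lambda'}(ff').
\end{equation}

\begin{lem}\label{lem:coef}
The map $\Psi_\lambda$ restricts to a bijection $\CU(t')_\gamma\to\CU(s)_{\bar\lambda}$. These maps match the cluster monomials of $t'$ with those of $s$, up to Laurent monomials in the frozen variables and powers of $v$.
\end{lem}

\begin{proof}
The vectors $\phi(-e_k+[Be_k]_+)$ and $-e_k+[B_se_k]_+$ have the same mutable coordinates. In each seed, the two exponents of $X'_k$ differ by the $k$-th column of the exchange matrix. So the variable $X'_k$ of $t'$ is sent to the variable $X'_k$ of $s$, multiplied by a frozen monomial and a power of $v$.

By \eqref{eq:Psi}, $\Psi_\lambda$ therefore matches, up to powers of $v$, the spanning elements of $\CT_k(t')_\gamma$ in \S\ref{ss:seed}(a) with those of $\CT_k(s)_{\bar\lambda}$. This proves the first statement.

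The mutation rule for the monomials $X^{Be_k}$ depends only on the mutable quiver. So the seeds $\mu_kt'$ and $\mu_ks$ are again related by a map with the two properties of $\phi$. The second statement follows by induction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cat}}
Let $\CN=\bigoplus_{\lambda\in L}\CN_\lambda$, where $\CN_{(\gamma,\alpha)}$ is a copy of $\CC_\gamma$. For $N\in\CN_\lambda$ and $N'\in\CN_{\lambda'}$, put
\[N\otimes N'=v^{\omega(\lambda,\lambda')}N\circ N'\in\CN_{\lambda+\lambda'}.\]
By Lemma~\ref{lem:regular} and the bilinearity of $\omega$, $\CN$ is an abelian monoidal category with exact tensor product. By \eqref{eq:Psi}, the maps $\Psi_\lambda$ give an algebra homomorphism $\Psi:K(\CN)\to\CU(s)$. It is injective on each $K(\CN_\lambda)$.

For $j\in F$, let $P_j$ be the module $M_j$ placed in degree $\lambda_j=(e_j,-\phi e_j)$. Then $\Psi(P_j)=1$. We have

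(a) {\it the $\lambda_j$ are linearly independent, and $\lambda\mapsto\bar\lambda$ identifies $L/\sum_j\BZ\lambda_j$ with $\Gamma(s)$.}

Indeed, if $\sum\nu_j\lambda_j=0$, then $\nu=Bm$ for some $m$, and $B_sm=\phi\nu=0$. So $m=0$. The second assertion holds because $(a,\alpha)\mapsto\phi a+\alpha$ is surjective, with kernel $\{(\nu,-\phi\nu):\nu\in\BZ^F\}$.

Let $0\ne N\in\CN_\lambda$. The classes of $P_j\otimes N$ and $N\otimes P_j$ have the same nonzero image under $\Psi$. So the isomorphism $r_j(N):P_j\otimes N\to N\otimes P_j$ has degree zero. Thus $(P_j,r_j)$ is a central object of $\CN$.

The objects $P_j\otimes P_k$ are simple, so $r_j(P_j)$ and $r_k(P_j)r_j(P_k)$ are nonzero scalars. We may multiply $r_j$ on $\CN_\lambda$ by $\chi_j(\lambda)$, for any character $\chi_j:L\to\BC^\times$. By (a), the values $\chi_j(\lambda_k)$ can be prescribed arbitrarily. So we may assume that all these scalars are $1$. The $P_j$ then form a commuting family of central objects with linearly independent degrees.

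For such a family, \cite[Appendix A]{KKK} constructs an abelian monoidal category $\CM=\CN[P_j\simeq\mathbf1]$ with exact tensor product, and an exact monoidal functor $\CN\to\CM$. The objects of $\CM$ are those of $\CN$. For $N\in\CN_\lambda$ and $N'\in\CN_{\lambda'}$,
\[\Hom_\CM(N,N')=\varinjlim\ \Hom_\CN(N\otimes P^\nu,\,N'\otimes P^{\nu'}),\]
where $\nu,\nu'\in\BN^F$ run over the pairs for which the two objects have the same degree in $L$.

By (a), $\CM=\bigoplus_{\delta\in\Gamma(s)}\CM_\delta$, where $\CM_\delta$ is the direct limit of the $\CN_\lambda$ with $\bar\lambda=\delta$ along the functors $-\otimes P_j$. These functors are exact and send simple objects to simple objects. So $\CM$ has finite length, its simple objects are the images of those of $\CN$, and
\[K(\CM_\delta)=\varinjlim K(\CN_\lambda).\]
The homomorphism $\Psi:K(\CM)\to\CU(s)$ is therefore injective. It is surjective by Proposition~\ref{prop:freeze} and Lemma~\ref{lem:coef}.

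Any seed obtained from $t$ by mutations in $K$ contains all $X_j$ with $j\in F$. So its monomials are classes of regular real simple modules. By Lemma~\ref{lem:coef}, every cluster monomial of $s$ is the class of a real simple object of $\CM$.

Finally, let $S\in\CN_{(\gamma,\alpha)}$ be a simple module pointed at $g$. Then $\Psi(S)$ is pointed at $\phi g+\alpha$. Suppose that $S'\in\CN_{(\gamma',\alpha')}$ is simple and pointed at $g'$, and that $\phi g+\alpha=\phi g'+\alpha'$. Then $g+\nu=g'+\nu'$ for some $\nu,\nu'\in\BN^F$. By \S\ref{ss:KLR}(b), $S\otimes P^\nu\cong S'\otimes P^{\nu'}$. So $S\cong S'$ in $\CM$. The same argument applies after any sequence of mutations in $K$. \qed

\medskip
Combining Theorem~\ref{thm:embed} with Theorem~\ref{thm:cat}, we obtain our main result.

\begin{thm}\label{thm:FG}
Let $\Delta$ be a triangulation of a marked surface and let $n\ge2$. The conclusions of Theorem~\ref{thm:cat} hold for every quantum seed with mutable quiver $Q_n^\circ(\Delta)$.
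\end{thm}

Reversing the orientation of $\Sigma$ reverses all arrows. So the theorem does not depend on the sign convention for exchange matrices.

\section{Applications}

\subsection{Skein algebras of marked surfaces}\label{ss:skein}
Let $\Sk(\Sigma)$ be Muller's skein algebra \cite{Mu} of a marked surface, localized at the boundary arcs. It is an algebra over $\BZ[v^{\pm1}]$, where $v^2$ is the Kauffman variable. It has a basis of \emph{multicurves}. These are isotopy classes of collections of noncrossing essential loops and arcs, in which each boundary arc has an arbitrary integer multiplicity.

A triangulation $\Delta$ gives a quantum seed $s_\Delta$ with mutable quiver $Q^\circ_2(\Delta)$ and $|d|=4$. Its variables are the arcs of $\Delta$, and the boundary arcs are frozen. We need two facts.

(a) {\it If $\Sigma$ has at least two marked points, then $\Sk(\Sigma)=\CU(s_\Delta)$. The Laurent expansion of a loop or an arc involves no negative powers of boundary arcs.} See \cite{Mu}.

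(b) {\it With respect to any $s_\Delta$, the multicurves are pointed, at pairwise different vectors.} See \cite{MQ}, and \cite{MSW} for $v=1$.

Theorem~\ref{thm:FG} and (a) give the following.

\begin{thm}\label{thm:Muller}
If $\Sigma$ has at least two marked points, then $\Sk(\Sigma)$ has a monoidal categorification $\CM(\Sigma)$. Every arc is the class of a real simple object.
\end{thm}

\subsection{Kauffman bracket skein algebras}
The Kauffman bracket skein algebra $\mathcal S(\Sigma)$ of the underlying unmarked surface is the subalgebra of $\Sk(\Sigma)$ spanned by the multicurves without arcs. To categorify it, we show that it is spanned by classes of simple objects.

For a frozen index $j$ and $0\ne f\in\CT(s)$, let $\nu_j(f)$ be the least exponent of $X_j$ in $f$. It is additive on products. We put $\nu_j(0)=\infty$.

\begin{lem}\label{lem:val}
Suppose that the row $j$ of $B$ is nonnegative. Let $\{f_g\}$ be a basis of $\CU(s)$, with $f_g$ pointed at $g$ and the vectors $g$ pairwise different. Then $\{f\in\CU(s):\nu_j(f)\ge0\}$ is spanned by the $f_g$ that it contains.
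\end{lem}

\begin{proof}
We have $\nu_j(f_g)=g_j$. Let $f=\sum c_gf_g\ne0$, and consider the $g$ with $c_g\ne0$ for which $g_j$ is minimal. Since $B$ is injective, one of them is not of the form $g'+Bm$ with $g'$ another such vector and $m\in\BN^K$. The monomial $X^g$ then occurs in no other term of $f$. Hence $\nu_j(f)=\min\{g_j:c_g\ne0\}$.
\end{proof}

\begin{thm}\label{thm:Kauffman}
Let $\Sigma$ be a connected compact oriented surface with nonempty boundary. Then $\mathcal S(\Sigma)$ is the Grothendieck ring of an abelian monoidal category of finite length with exact tensor product.
\end{thm}

\begin{proof}
Place four marked points on each boundary component. Let $b$ be a boundary arc. Choose a triangulation $\Delta$ containing an arc $x$ that cuts off a triangle formed by $b$ and a neighbouring boundary arc. The row $b$ of the exchange matrix has its only nonzero entry at $x$. The two neighbours of $b$ give opposite signs, so we may assume that this entry is positive.

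We claim that $\nu_b(y)=0$ for every essential loop $y$ and every arc $y\ne b$. A loop avoids the triangle cut off by $x$, so its expansion does not involve $b$. For an arc, $\nu_b(y)\ge0$ by \S\ref{ss:skein}(a). At $v=1$, the exchange relations are subtraction-free, and in each of them one of the two monomials does not involve $b$. By induction on flips, the least exponent of $b$ in $y$ is $0$ at $v=1$. The claim follows.

So the value of $\nu_b$ on a multicurve is the multiplicity of $b$ in it. Let $\Sk_b$ be the span of the multicurves in which this multiplicity is nonnegative. Applying Lemma~\ref{lem:val} to the multicurves, we get $\Sk_b=\{f:\nu_b(f)\ge0\}$. Applying it to the simple objects of $\CM(\Sigma)$, we see that $\Sk_b$ is spanned by classes of simple objects.

The algebra $\Sk(\Sigma)$ is graded by the number of endpoints at each marked point. The monomials $X^{Be_k}$ have degree $0$, so the classes of simple objects are homogeneous. A multicurve of degree $0$ whose boundary multiplicities are all nonnegative has no arcs. So $\mathcal S(\Sigma)$ is the part of degree $0$ in $\bigcap_b\Sk_b$, and it is spanned by classes of simple objects.

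Take the full subcategory of $\CM(\Sigma)$ consisting of the objects whose composition factors have classes in $\mathcal S(\Sigma)$. It is abelian, and its Grothendieck group is $\mathcal S(\Sigma)$. It is closed under tensor products, because $\mathcal S(\Sigma)$ is a subalgebra spanned by a subset of the basis of simple objects.
\end{proof}

\subsection{Bands}
A \emph{band} is obtained from a multicurve by replacing each family of $k$ parallel loops by the $k$-th Chebyshev polynomial of the second kind in that loop \cite{Th}.

We recall Qin's notion of a triangular basis \cite{Q1}. With respect to a seed, it is a basis $\{f_g\}_{g\in\BZ^J}$ with the following properties.
\begin{itemize}
\item Each $f_g$ is pointed at $g$ and is invariant under the bar involution, which fixes the $X^a$ and inverts $v$.
\item It contains the cluster monomials of the seed and of its shift.
\item For each $j$, the product $X_jf_g$ is a power of $v$ times $f_{g+e_j}+\sum_{0\ne m\in\BN^K}c_mf_{g+e_j+Bm}$, with $c_m\in v^{-1}\BZ[v^{-1}]$. Here the sign of $d$ is suitably normalized.
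\end{itemize}
Such a basis is unique if it exists. The \emph{common} triangular basis has these properties for every seed. The theorem of Qin and Shen \cite{QS}, which we use only here, states that the bands form the common triangular basis of $\Sk(\Sigma)$.

\begin{cor}\label{cor:band}
In Theorems~\ref{thm:Muller} and \ref{thm:Kauffman}, the classes of the normalized simple objects are exactly the bands.
\end{cor}

\begin{proof}
We use the notation of Section 4. By \cite{KK}, the normalized simple modules of $\CC$, localized at the frozen variables, form the common triangular basis of $\CU(t)$.

Let $S$ be a simple module pointed at $g$, and let $j\in F$. The module $M_j\circ S$ has a composition factor $S'$ that is pointed at $g+e_j$ after normalization. We have $|S'|<|S|$ unless $M_j\circ S$ is simple. By iteration, some regular simple module is pointed at a vector in $g+\BN^F$. Hence every vector occurs as the leading exponent of a simple object of $\CM$.

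The regular simple modules span a subalgebra, so they inherit the third property above. The maps $\Psi_\lambda$ commute with the bar involution. By \eqref{eq:Psi}, they preserve products up to a power of $v$. All cluster monomials are classes of simple objects by Theorem~\ref{thm:cat}. So the normalized simple objects of $\CM(\Sigma)$ form the triangular basis with respect to $s_\Delta$. By uniqueness and \cite{QS}, they are the bands.
\end{proof}

\end{document}
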